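# Brane quantization of mirror curves and their spectral determinants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the formula conjectured by Grassi–Hatsuda–Mariño and Codesido–Grassi–Mariño for the spectral determinant of a quantized mirror curve at $\hbar=2\pi$, with the free energies written in B-model terms. The Newton polygon, and hence the genus $g$, is arbitrary. For every $\hbar\in2\pi\mathbb Q_{>0}$, we realize $L^2(\mathbb R)$ as the $L^2$-cohomology of the mirror of a space-filling brane. This identifies the kernel and cokernel of the quantized curve with the cohomology of a coherent sheaf on a compact curve. At $\hbar=2\pi$ the sheaf is a line bundle of degree $g-1$, and the determinant is its normalized theta function.

## 1. Introduction

The topological string/spectral theory correspondence was proposed by Grassi–Hatsuda–Mariño [GHM] for mirror curves of genus one, and by Codesido–Grassi–Mariño [CGM] in every genus. Let $X$ be a toric Calabi–Yau threefold whose polygon $\Delta$ has $g\ge1$ interior lattice points. Weyl quantization of its mirror curve gives the operator
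$$\mathsf O=\sum_{m\in\Delta\cap\mathbb Z^2}a_m\,e^{m_1\mathsf x_1+m_2\mathsf x_2},\qquad[\mathsf x_1,\mathsf x_2]=i\hbar,$$
on $L^2(\mathbb R)$. The interior coefficients $\kappa_m=e^{\mu_m}$ are the moduli, and the boundary coefficients $\xi$ are the mass parameters. The conjecture states that the spectral determinant $\Xi(\kappa)=\det(\mathsf O_0^{-1}\mathsf O_\kappa)$ is
$$\Xi(\kappa)=\sum_{n\in\mathbb Z^g}\exp J(\mu+2\pi in),\tag{1.1}$$
where the grand potential $J$ is assembled from the free energies of $X$. In the *maximally supersymmetric* case $\hbar=2\pi$ it reads
$$J=A(\xi)+\frac1{8\pi^2}(\mathsf E-1)(\mathsf E-2)F_0+F_1+F_1^{\rm NS}.\tag{1.2}$$
Here $\mathsf E=\sum t_m\partial_{t_m}$ is the Euler operator of the flat coordinates, $F_0$ is the prepotential, and $A(\xi)$ is a normalizing constant. The B-model expression for the genus one terms (cf. [HK]) is
$$F_1+F_1^{\rm NS}=-\frac12\log\det\Big(\frac{\partial t}{\partial\kappa}\Big)-\frac18\log\operatorname{Disc},\tag{1.3}$$
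where $\operatorname{Disc}$ is the discriminant. Precise definitions are given in Section 6.

For several families, the trace class property behind (1.1) was proved in [KM, LST]. A four-dimensional limit of (1.1) was established in [BGT]. Eigenfunctions at special values of $\hbar$ were proposed and tested in [MZ, Za]. The closest rigorous work is that of Doran–Kerr–Sinha Babu [DKS], who deduced from the conjecture that the spectrum at $\hbar=2\pi$ should be governed by a $K_2$-regulator. For tempered curves of genus one with $\Delta\subset\mathbb R\times[-1,1]$, they proved one of the two predicted inclusions, and the other for almost all eigenvalues.

In this article we treat all polygons at once, using an idea from brane quantization [GW]. Suen and Yau [SY] describe the SYZ mirror of a space-filling brane by automorphy factors made of clock and shift matrices. They then identify a quantum torus at a root of unity with the holomorphic endomorphisms of this bundle. We show that the $L^2$-cohomology of such a bundle is the representation $L^2(\mathbb R)$. The difference operator $\mathsf O$ thereby becomes a bundle map, which can be studied locally. Our main result is the following.

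**Theorem 1.1 (= Theorem 6.1).** *Let $X$ be the toric Calabi–Yau threefold given by a regular unimodular triangulation of any convex lattice polygon with $g\ge1$ interior lattice points. Let $\hbar=2\pi$, and let the mass parameters be positive. Then (1.1) holds in the large radius domain of $X$, with $J$ given by (1.2) and (1.3).*

Theorem 5.2 gives a version of the formula near every smooth curve, in any symplectic frame. The genus one terms are taken in the form (1.3), and we do not prove that this equals the corresponding series of refined BPS invariants. That question concerns only a nowhere vanishing factor in (1.1), so it does not affect the spectrum (Remark 6.2). The constant $A(\xi)$ is fixed by $\Xi(0)=1$, and we do not evaluate it.

The proof rests on a mirror theorem for all rational Planck constants. We do not prove (1.1) for $\hbar\ne2\pi$, but we do obtain an exact quantization condition.

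**Theorem 1.2 (= Theorem 4.3).** *Let $\hbar\in2\pi\mathbb Q_{>0}$, and let the mass parameters be nonnegative, and positive at the vertices. There is an explicit flat family of coherent sheaves $\mathcal N_\kappa$, supported on compact curves in a toric surface, such that*
$$\ker\mathsf O_\kappa\cong H^0(\mathcal N_\kappa),\qquad\operatorname{coker}\mathsf O_\kappa\cong H^1(\mathcal N_\kappa).$$
*The divisor of $\Xi$ is the theta divisor of this family.*

In particular, both inclusions predicted in [DKS, §1] hold for every reflexive polygon, at every smooth member of the family (Corollary 5.1).

### 1.1. Main ideas and organization of the article

Section 2 defines $\mathsf O$ as a quadratic form and shows that $\Xi$ exists.

Section 3 introduces the mirror bundle $\check E$. Its curvature has signature $(1,1)$, so its $L^2$-cohomology is concentrated in degree one. Two weights attached to $\Delta$ give the form domain of $\mathsf O$ and its dual.

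Section 4 extends $\check E$ to a toric compactification by means of these weights. The extensions are locally free away from certain real walls in the boundary. Positivity of the masses makes the contributions of the walls cancel in the cone of $\mathsf O$, and Theorem 1.2 follows.

Section 5 specializes to $\hbar=2\pi$. We show that the conjectured expression is entire, has the same divisor as $\Xi$, and grows slowly. It is therefore a constant multiple of $\Xi$. Section 6 evaluates it at large radius.

## 2. Quantized mirror curves

This section fixes notation and defines the spectral determinant. Here $\hbar>0$ is arbitrary.

Let $I$ be the set of interior lattice points of $\Delta$, and assume $0\in I$. Write $a=(\kappa,\xi)$ with $\kappa=(a_m)_{m\in I}\in\mathbb C^g$. We call $\xi$ *admissible* if its entries are nonnegative, and positive at the vertices. Admissibility is assumed whenever an operator appears.

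If an edge $e$ has lattice points $m^0,\dots,m^\ell$ in clockwise order, its *edge polynomial* is $Q_e(u)=\sum_ja_{m^j}u^j$. For admissible $\xi$ it has no root in $[0,\infty)$. We also put
$$h(x)=\max_{m\in\Delta}m\cdot x,\qquad v\times v'=v_1v_2'-v_2v_1',\qquad m^\perp=(-m_2,m_1).$$

Let $\mathsf W_m=e^{m\cdot\mathsf x}$. Let $\mathcal Q=\bigcap_{m\in\Delta\cap\mathbb Z^2}\operatorname{Dom}\mathsf W_{m/2}$, with the graph norm, and let $\mathcal Q^*$ be its antidual. We regard $\mathsf W_m$ as the map $\mathcal Q\to\mathcal Q^*$ given by the form $\langle\mathsf W_{m/2}\psi,\mathsf W_{m/2}\phi\rangle$. Set
$$\mathsf O_\kappa=\sum_ma_m\mathsf W_m:\mathcal Q\to\mathcal Q^*.$$
Thus the quantized curve is understood as a form sum.

As in [LST], we use coherent states. On $L^2(\mathbb R^2)$ consider the connection $\nabla=d+\frac i{2\hbar}x\times dx$. The operator $\mathsf a=\nabla_{x_1}-i\nabla_{x_2}$ satisfies $[\mathsf a,\mathsf a^*]=2/\hbar$. The operators
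$$m\cdot\mathsf x=m\cdot x+i\hbar\,m^\perp\cdot\nabla_x$$
commute with $\nabla_x$ and satisfy $[\mathsf x_1,\mathsf x_2]=i\hbar$. Hence $L^2(\mathbb R^2)=L^2(\mathbb R)\otimes\mathcal H_x$, where $\mathcal H_x$ is the Fock space of $\mathsf a$.

Tensoring with the vacuum gives an isometry $\mathsf B$ from $L^2(\mathbb R)$ onto $\ker\mathsf a$. This kernel consists of the square integrable functions $e^{-|x|^2/4\hbar}f(x_1-ix_2)$ with $f$ entire. In the vacuum, $i\hbar\,m^\perp\cdot\nabla_x$ has a centered Gaussian distribution of variance $\hbar|m|^2/2$. Therefore
$$\int e^{m\cdot x}|\mathsf B\psi|^2dx=e^{\hbar|m|^2/4}\,\|\mathsf W_{m/2}\psi\|^2,\tag{2.1}$$
where both sides may be infinite.

**Lemma 2.1.** *The space $\mathcal Q$ consists of the $\psi$ with $e^{h/2}\mathsf B\psi\in L^2$. The map $\mathsf O_0$ is invertible, and $\mathsf O_0^{-1}\mathsf W_m$ is of trace class on $\mathcal Q$ for $m\in I$.*

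*Proof.* By (2.1), both $\|\psi\|_{\mathcal Q}^2$ and $\langle\mathsf O_0\psi,\psi\rangle$ are comparable to $\int e^h|\mathsf B\psi|^2$. This proves the first two claims.

Use $\mathsf O_0$ as the inner product of $\mathcal Q$, and let $(\psi_j)$ be an orthonormal basis. The mean value inequality gives $|\mathsf B\psi(x)|^2\le c\int_{|x'-x|<1}|\mathsf B\psi|^2$, uniformly in $x$. Hence $\sum_j|\mathsf B\psi_j(x)|^2\le c'e^{-h(x)}$. By (2.1), the trace of the positive operator $\mathsf O_0^{-1}\mathsf W_m$ is at most $c'\int e^{m\cdot x-h(x)}dx$. This is finite because $m$ is interior. ∎

The *spectral determinant* of [CGM] is the entire function
$$\Xi(\kappa)=\det\Big(1+\sum_{m\in I}\kappa_m\mathsf O_0^{-1}\mathsf W_m\Big).$$
It depends continuously on $\xi$. On an affine line $\kappa(s)$ with $\Xi(\kappa(0))\ne0$, it is a constant times $\det(1+s\mathsf K)$ with $\mathsf K$ of trace class. Therefore [Si, Ch. 3]
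$$\log|\Xi(\kappa(s))|\le o(|s|)\qquad(s\to\infty).\tag{2.2}$$

## 3. The mirror bundle and its $L^2$-cohomology

From now on $\hbar=2\pi r/N$, with $r,N$ coprime positive integers. Subsection 3.1 constructs a bundle on which the quantum torus acts. Subsection 3.2 recovers $\mathsf O_\kappa$ from its cohomology.

### 3.1. The mirror bundle

Let $T=\mathbb C^2/\frac{2\pi i}N\mathbb Z^2\cong(\mathbb C^\times)^2$, with coordinate $z=x+iy$ and a flat metric. Put $R=rN$ and $\zeta^b=e^{2\pi ib/R}$ for $b\in\mathbb Q$. Let $C,S$ be the clock and shift matrices of size $R$, with $CS=\zeta SC$. For $n\in\mathbb Z^2$ set $U_n=\zeta^{-n_1n_2/2}C^{n_1}S^{n_2}$, so that
$$U_nU_{n'}=\zeta^{\frac12n\times n'}U_{n+n'}.\tag{3.1}$$

Let $\check E\to T$ be the Hermitian bundle whose sections are the maps $s:\mathbb C^2\to\mathbb C^R$ with
$$s\big(z+\tfrac{2\pi i}Nn\big)=e^{\frac i{2r}y\times n}\,U_n\,s(z).$$
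It carries the unitary connection $\nabla=d+\frac i{2\hbar}(x\times dx+y\times dy)$. If we write $s=e^{-x\times y/2\hbar}F$, then $\nabla^{0,1}$ becomes the usual $\bar\partial$ on $F$. The automorphy condition becomes
$$F\big(z+\tfrac{2\pi i}Nn\big)=e^{\frac1{2r}z\times n}\,U_n\,F(z).\tag{3.2}$$

By (3.1), the matrices
$$\Phi(\mathsf W_m)=e^{m\cdot z}\,U_{rm^\perp},\qquad m\in\mathbb Z^2,$$
define holomorphic endomorphisms of $\check E$. They obey the same relations $\mathsf W_m\mathsf W_{m'}=e^{\frac{i\hbar}2m\times m'}\mathsf W_{m+m'}$ as the Weyl operators. For $r=1$ and $N$ even, $\check E$ and $\Phi$ are the local mirror brane and mirror transform of [SY, §§4–5], up to conventions.

### 3.2. Weighted cohomology

Let $L^\bullet_\pm$ be the complex of $\check E$-valued $(0,\bullet)$-forms $s$ such that $e^{\pm h/2}s$ and $e^{\pm h/2}\bar\partial s$ are square integrable. Since $|\Phi(\mathsf O_\kappa)|=O(e^h)$, we have a map of complexes $\Phi(\mathsf O_\kappa):L_+^\bullet\to L_-^\bullet$.

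We first compute the harmonic forms without a weight. Write $L^2(T,\check E)=L^2(\mathbb R^2)\otimes\mathcal H_y$, where $\mathcal H_y$ is the space of sections over the compact $y$-torus. The operator $\mathsf b=\nabla_{y_1}-i\nabla_{y_2}$ satisfies $[\mathsf b,\mathsf b^*]=2/\hbar$, so $\mathsf b^*$ is injective. Up to sign, the degree of $\check E$ on this torus is $R(2\pi/N)^2/2\pi\hbar=1$. By Riemann–Roch, $\ker\mathsf b$ is spanned by one unit vector $\vartheta$, and $\mathcal H_y$ is the Fock space of $\mathsf b$.

The operators $\mathsf c_\pm=\mathsf a\pm i\mathsf b$ are independent annihilation operators with $[\mathsf c_\pm,\mathsf c_\pm^*]=4/\hbar$. We have
$$\bar\partial=\epsilon_+\mathsf c_++\epsilon_-\mathsf c_-^*,\qquad\epsilon_\pm=\tfrac14(\pm d\bar z_1+i\,d\bar z_2).$$
Take $\epsilon_\pm$ to be orthonormal, and let $\mathsf n_\pm\in\{0,1\}$ be the degree in $\epsilon_\pm$. Then $\mathsf D=\bar\partial+\bar\partial^*$ satisfies
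$$\mathsf D^2=\mathsf c_+^*\mathsf c_++\mathsf c_-^*\mathsf c_-+\tfrac4\hbar(\mathsf n_++1-\mathsf n_-).$$
Thus $\mathsf D=1\otimes\mathsf D_0$, where the first factor is $L^2(\mathbb R)$ and $\mathsf D_0$ has compact resolvent. The harmonic forms are the $(0,1)$-forms
$$\iota\psi=(\mathsf B\psi\otimes\vartheta)\,\epsilon_-,\qquad\psi\in L^2(\mathbb R).$$
Let $\Pi$ be the harmonic projector, and put $\mathsf H=\bar\partial^*\mathsf D^{-2}(1-\Pi)$.

**Lemma 3.1.** *The operators $\Pi$ and $\mathsf H$ are bounded for the norms $\|e^{\pm h/2}s\|$.*

*Proof.* We use the method of Combes–Thomas [CT]. For $v\in i\mathbb R^2$ we have $e^{v\cdot x}\mathsf De^{-v\cdot x}=\mathsf D+c(v)$, where $c(v)$ is a constant endomorphism of the exterior algebra, linear in $v$. Extend $c$ complex linearly to $\mathbb C^2$.

Fix $\lambda\notin\operatorname{spec}\mathsf D_0$. By analytic Fredholm theory, the $v$ for which $\mathsf D_0+c(v)-\lambda$ is not invertible form an analytic subset of $\mathbb C^2$. This subset is invariant under translation by $i\mathbb R^2$ and does not contain $0$. Hence it is empty.

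So $(\mathsf D+c(v)-\lambda)^{-1}$ is entire in $v$. By analytic continuation, it agrees with $e^{v\cdot x}(\mathsf D-\lambda)^{-1}e^{-v\cdot x}$ between compactly supported forms. Let $\mathbf 1_k$ be the indicator function of the unit square at $k\in\mathbb Z^2$ in the $x$-plane. Taking $v$ real and parallel to $k-l$, we get for every $M$
$$\|\mathbf 1_k(\mathsf D-\lambda)^{-1}\mathbf 1_l\|\le c_Me^{-M|k-l|},$$
uniformly for $\lambda$ on a small circle around $0$.

Since $h$ is Lipschitz, Schur's test shows that these resolvents are bounded for the weighted norms. Contour integration gives the same for $\Pi$ and for $\mathsf D^{-1}(1-\Pi)$. The component of degree $-1$ of the latter is $\mathsf H$. ∎

**Proposition 3.2.** *The complexes $L_\pm^\bullet$ have cohomology only in degree one. There are isomorphisms $H^1(L_+^\bullet)\cong\mathcal Q$ and $H^1(L_-^\bullet)\cong\mathcal Q^*$ under which $\Phi(\mathsf O_\kappa)$ induces $\mathsf O_\kappa$.*

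*Proof.* Compactly supported forms are dense in $L_\pm^\bullet$ for the graph norm. By Lemma 3.1, the identities $1-\Pi=\bar\partial\mathsf H+\mathsf H\bar\partial$ and $\bar\partial\Pi=\Pi\bar\partial=0$ extend to $L_\pm^\bullet$. The cohomology is therefore the image of $\Pi$.

For the weight $e^{h/2}$, this image is $\iota\mathcal Q$ by Lemma 2.1. The two weighted $L^2$-spaces are dual, and the two projectors are adjoint. Hence integration against $\iota\mathcal Q$ identifies the other image with $\mathcal Q^*$.

The automorphy condition gives $e^{im\cdot y}U_{rm^\perp}=\exp(\hbar\,m^\perp\cdot\nabla_y)$ on $\mathcal H_y$. The expectation of this operator in the vacuum $\vartheta$ is $e^{-\hbar|m|^2/4}$, which cancels the Gaussian factor in (2.1). By polarization,
$$\int_T\langle\Phi(\mathsf W_m)\iota\psi,\iota\phi\rangle=\langle\mathsf W_{m/2}\psi,\mathsf W_{m/2}\phi\rangle$$
for $\psi,\phi\in\mathcal Q$ and $m\in\Delta\cap\mathbb Z^2$. ∎

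## 4. The mirror theorem

We now compute the cone of $\Phi(\mathsf O_\kappa)$ locally on a compactification of $T$. Subsection 4.1 describes $\check E$ near the boundary, and Subsection 4.2 proves Theorem 1.2.

### 4.1. The mirror bundle at infinity

Let $\overline T$ be a smooth projective toric surface whose fan refines the normal fan of $\Delta$. Each edge $e$ determines a one-dimensional orbit $D_e\subset\overline T$.

Imposing the conditions that define $L_\pm^\bullet$ locally on $\overline T$ gives complexes of sheaves $\mathscr L_\pm^\bullet$. These sheaves are fine, because smooth functions on $\overline T$ have bounded differentials in the flat metric. Let $\mathcal E_\pm\subset\mathscr L_\pm^0$ be the subsheaves of holomorphic sections, and define
$$\mathcal N_\kappa=\mathcal E_-\big/\Phi(\mathsf O_\kappa)\mathcal E_+.\tag{4.1}$$

Fix an edge $e$. After a change of basis in $SL_2(\mathbb Z)$, we may assume that $e\subset\{m_1=-d\}$ and $\Delta\subset\{m_1\ge-d\}$, with $d\ge1$. The formulas of Subsection 3.1 keep their form, for another family of unitary matrices satisfying (3.1). Near a point of $D_e$, the functions $w=e^{Nz_1}$ and $z_2$ are coordinates, $D_e=\{w=0\}$, and $h=-d\,x_1+O(1)$.

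By (3.1), $U_{(1,0)}$ has $R$ distinct eigenvalues $e^{2\pi i\nu}$, with $\nu$ real. Choose unit eigenvectors $\mathbf v_\nu=\mathbf v_{\nu+1}$. By (3.2), the function
$$F=e^{iz_1z_2/2\hbar}\,w^\nu\,\mathbf v_\nu$$
defines a holomorphic section $s_\nu$ on $\{w\ne0\}$, and $s_{\nu+1}=ws_\nu$. Taking one $\nu$ from each class modulo $\mathbb Z$ gives an orthogonal frame. We have
$$e^{\pm h/2}|s_\nu|\asymp|w|^{\gamma_\pm(\nu)},\qquad\gamma_\pm(\nu)=\nu-\frac{y_2}{2\pi r}\mp\frac d{2N}.\tag{4.2}$$
Note that $\gamma_-(\nu-d/N)=\gamma_+(\nu)$.

Relation (3.1) gives $U_{r(-j,-k)}=e^{i\hbar jk/2}\,U_{(0,-rk)}U_{(1,0)}^{-rj}$. Hence, for all $j,k\in\mathbb Z$,
$$\Phi(\mathsf W_{(-k,j)})\,s_\nu=c_{k,\nu}\,\big(e^{z_2+i\hbar k/2-2\pi ir\nu}\big)^j\,s_{\nu-k/N},\tag{4.3}$$
with constants $|c_{k,\nu}|=1$. In particular, the matrix entry of $\Phi(\mathsf O_\kappa)$ from $s_\nu$ to $s_{\nu-d/N}$ is holomorphic in $(w,z_2)$. On $w=0$ it is a unit times
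$$Q_e\big(e^{x_2-2\pi ir\gamma_+(\nu)}\big).\tag{4.4}$$

We need a weighted Dolbeault lemma, of a kind familiar from the theory of parabolic bundles.

**Lemma 4.1.** *Let $\gamma(z_2)$ be continuous and real, with $0<\gamma(z_2^0)<1$. Consider the germs at $(0,z_2^0)$ of $(0,\bullet)$-forms $f$ on $\{w\ne0\}$ such that $|w|^\gamma f$ and $|w|^\gamma\bar\partial f$ are square integrable for the metric $|dw/w|^2+|dz_2|^2$. They form a resolution of the ring of holomorphic germs.*

*Proof.* Let $\mathsf T$ be contraction with $\bar w\partial_{\bar w}$, followed by convolution on the group $\mathbb C^\times$ with $\frac1{\pi(w-1)}$. This kernel is a fundamental solution of $\bar w\partial_{\bar w}$. The function $|w|^\gamma/|w-1|$ is integrable for Haar measure, uniformly for $\gamma$ in compact subsets of $(0,1)$. So $\mathsf T$ is bounded on the weighted space over $\mathbb C^\times\times\mathbb D$, where $\mathbb D$ is a small disc around $z_2^0$.

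The identity $\bar\partial\mathsf T+\mathsf T\bar\partial=1$ holds for forms that are smooth and compactly supported in $w$. By density it holds on the domain of $\bar\partial$.

Let $f$ be a closed germ, and let $\chi(w)$ be a cutoff equal to $1$ near $0$. Near $w=0$ we have
$$f=\bar\partial\mathsf T(\chi f)+f',\qquad f'=\mathsf T(\bar\partial\chi\wedge f).$$
The form $f'$ contains no $d\bar w$, is holomorphic in $w$ across $0$, and is bounded by an $L^2$-function of $z_2$.

In degree two, $f'=0$. In degree one, the Cauchy transform of $f'$ in $z_2$ is a primitive, and it lies in the weighted space because $\gamma>0$. In degree zero, $f=f'$ is a holomorphic germ. Conversely, holomorphic germs lie in the weighted space, again because $\gamma>0$. ∎

### 4.2. The cone of the quantized curve

**Proposition 4.2.** *The cone of $\Phi(\mathsf O_\kappa):\mathscr L_+^\bullet\to\mathscr L_-^\bullet$ has a single cohomology sheaf, namely $\mathcal N_\kappa$ in degree zero. Locally on $\overline T$, this sheaf is the cokernel of a square holomorphic matrix whose determinant is not identically zero.*

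*Proof.* Near a boundary point lying on none of the $D_e$, one vertex monomial dominates all the others. There $\Phi(\mathsf O_\kappa)$ has an inverse of size $O(e^{-h})$, so it is an isomorphism of complexes. In particular $\det\Phi(\mathsf O_\kappa)\not\equiv0$, and at points of $T$ the claim follows from the ordinary Dolbeault lemma.

Let $p\in D_e$. The frame $(s_\nu)$ splits each stalk $\mathscr L_{\pm,p}^\bullet$ into $R$ summands. Call a summand *critical* if its exponent in (4.2) is an integer at $p$. By Lemma 4.1, each noncritical summand resolves a free module of rank one. This module is generated by the $s_\nu$ whose exponent lies in $(0,1)$. If no summand is critical, we are done.

Otherwise there is exactly one critical summand on each side. They are generated by $s_\nu$ and $s_{\nu-d/N}$, where $\gamma_+(\nu)=0$ at $p$, and they have the same weight. By (4.4), the matrix entry between them is a nonzero multiple of $Q_e(e^{x_2})>0$ at $p$. So this entry is an isomorphism between the two critical summands.

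Gaussian elimination now removes both critical summands. It changes neither the cohomology of the cone nor the quotient (4.1). What remains is the Schur complement, a holomorphic matrix acting between the noncritical summands. Its determinant is not identically zero, and the claim follows. ∎

Definition (4.1) also makes sense on $\overline T\times\mathbb C^g$, and the presentations just found are holomorphic in $\kappa$. Hence the $\mathcal N_\kappa$ form a flat family of coherent sheaves with one-dimensional support. On $T$ the support is the curve $\det\Phi(\mathsf O_\kappa)=0$. Curves of this kind also occur in the Hofstadter problem [HKT].

Suppose such a family has Euler characteristic zero. By Grauert's theorem, its cohomology is computed locally on the base, compatibly with base change, by a square holomorphic matrix. The divisor of the determinant of this matrix is the *theta divisor* of the family.

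**Theorem 4.3.** *For $\hbar\in2\pi\mathbb Q_{>0}$ and admissible $\xi$, there is an exact sequence*
$$0\to H^0(\overline T,\mathcal N_\kappa)\to\mathcal Q\xrightarrow{\ \mathsf O_\kappa\ }\mathcal Q^*\to H^1(\overline T,\mathcal N_\kappa)\to0.$$
*Moreover $\chi(\mathcal N_\kappa)=0$, and the divisor of $\Xi$ is the theta divisor of the family $(\mathcal N_\kappa)$.*

*Proof.* The sheaves $\mathscr L_\pm^\bullet$ are fine. By Proposition 4.2, the cone of $L_+^\bullet\to L_-^\bullet$ therefore computes $H^\bullet(\overline T,\mathcal N_\kappa)$. Proposition 3.2 gives the exact sequence. By Lemma 2.1, $\mathsf O_\kappa$ has index zero.

To compare multiplicities, take a line $\kappa(s)$ on which $\Xi\not\equiv0$. The preceding arguments apply unchanged with coefficients in $\mathbb C[s]/(s^k)$, since (4.4) does not involve $\kappa$. So the two cokernels over this ring have the same dimension.

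For large $k$, that dimension is the order of vanishing of either determinant at $s=0$. For a finite matrix this follows from the Smith normal form. The Fredholm case reduces to the finite one by a Schur complement. ∎

## 5. The spectral determinant at $\hbar=2\pi$

For the rest of the article $r=N=1$. Subsection 5.1 identifies $\mathcal N_\kappa$, and Subsection 5.2 states the determinant formula. The last two subsections prove it.

### 5.1. The line bundle on the mirror curve

Now $\check E$ is a line bundle, and $\Phi(\mathsf O_\kappa)$ is the function
$$P=\sum_mP_m,\qquad P_m=(-1)^{m_1m_2}a_me^{m\cdot z}.$$
Let $\Sigma^\circ=\{P=0\}\subset T$, and let $\Sigma\subset\overline T$ be its closure. The curve $\Sigma$ has arithmetic genus $g$, and it is smooth for general $\kappa$. Put
$$\omega=\operatorname{Res}\frac{dz_1\wedge dz_2}P=-\frac{dz_1}{\partial_{z_2}P}.$$
The forms $e^{m\cdot z}\omega$, $m\in I$, are a basis of sections of the dualizing sheaf. If the edge polynomials have simple roots, then $\Sigma$ meets the boundary transversally, with one puncture $p$ for each root $u_p$. In that case $e^{m\cdot z}\omega$ has at most simple poles for every $m\in\Delta\cap\mathbb Z^2$.

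The polynomials $P$ for which $\Sigma^\circ$ is singular form an irreducible family. Some member has an ordinary node: take a polynomial with positive coefficients and subtract its minimum over $z\in\mathbb R^2$. By biduality [GKZ, Ch. 1], the closure of the family is a hypersurface, and its general point has exactly one singularity, a node. We write $\operatorname{Disc}$ for its irreducible equation.

By (4.4), $\Sigma$ avoids the points where a summand is critical. So $\mathcal N_\kappa=\mathcal E_-|_\Sigma$ is a line bundle. By (3.2), the operator
$$\nabla^{\rm hol}=d+\frac1{4\pi i}\,z\times dz,$$
acting on $F$, is a holomorphic connection on $\check E$. Its curvature is $\frac1{2\pi i}dz_1\wedge dz_2$, so it is flat along $\Sigma^\circ$. In terms of $f=e^{z_1z_2/4\pi i}F$, the two automorphy factors are $1$ and $e^{z_1}$, and the connection is $d-z_2\,dz_1/2\pi i$. Up to duality, this is Deligne's bundle [De]. Its monodromy is the regulator of the symbol $\{e^{z_1},e^{z_2}\}$.

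In the coordinates of Subsection 4.1,
$$\nabla^{\rm hol}s_\nu=\Big(\nu-\frac{z_2}{2\pi i}\Big)\frac{dw}w\,s_\nu.\tag{5.1}$$
For each root $u_p$, counted with multiplicity, put $\rho_p=\frac1{2\pi i}\log(-u_p)$, using the principal branch. At the corresponding puncture, $\mathcal N_\kappa$ is generated by the $s_\nu$ with $\gamma=\gamma_-(\nu)\in(0,1)$. By (4.4) we have $u_p=e^{x_2-2\pi i\gamma}$ there. Hence
$$\nu-\frac{z_2(p)}{2\pi i}=-\rho_p-\frac{d-1}2.\tag{5.2}$$

**Corollary 5.1.** *Let $\Delta$ be reflexive. Let $\varphi=\sum_{m\ne0}a_mZ^m$ have all its edge polynomials equal to powers of $1+u$. Suppose that the compactified curve $\varphi+\lambda=0$ is smooth. Then $\lambda$ is an eigenvalue of $\sum_{m\ne0}a_m\mathsf W_m$ at $\hbar=2\pi$ if and only if the regulator of $\{-Z_1,-Z_2\}$ projects to zero in the Jacobian of this curve. Such an eigenvalue is simple.*

*Proof.* All boundary lattice points are primitive, so $(-1)^{m_1m_2}=-(-1)^{m_1+m_2}$ for them. With $\kappa_0=-\lambda$ and $Z_j=-e^{z_j}$, we get $-P=\varphi+\lambda$.

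Here $d=1$ and $\rho_p=0$. By (5.1) and (5.2), $\nabla^{\rm hol}$ is a connection on $\mathcal N_\kappa$ without poles. Thus $\mathcal N_\kappa$ has degree zero, and up to sign its class is the projection of the regulator. Apply Theorem 4.3. ∎

### 5.2. The prepotential and the determinant formula

Fix a vertex $m_0$, and scale the coefficients so that $a_{m_0}=1$. This does not change $\Xi$. The roots of $Q_e$ are symmetric under conjugation, so the sum of $\log(-u_p)$ over them is $\log(a_{m^0}/a_{m^\ell})$. Summing over the edges gives $\sum_p\rho_p=0$.

Conversely, any complex $\rho$ with $|\operatorname{Re}\rho_p|<\frac12$ and $\sum\rho_p=0$ determines boundary coefficients. Let $\mathcal M$ be the space of pairs $(\kappa,\rho)$ for which $\Sigma$ is smooth. The bundle $\mathcal N=\mathcal E_-|_\Sigma$ is defined over all of $\mathcal M$.

A *marking* is a collection $A_l,B_l\in H_1(\Sigma^\circ,\mathbb Z)$ that maps to a symplectic basis of $H_1(\Sigma,\mathbb Z)$. It determines the period matrix $\tau$ and Riemann's theta characteristic $K^{1/2}$. We use two classical facts [Fa, At, Jo].

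- **(R)** Let $L_\upsilon$ be the flat line bundle on $\Sigma$ with trivial $A$-monodromy and $B$-monodromy $e^{2\pi i\upsilon}$. The theta divisor of the family $K^{1/2}\otimes L_\upsilon$ is the divisor of $\theta(\upsilon,\tau)=\sum_{n\in\mathbb Z^g}e^{\pi in\cdot\tau n+2\pi in\cdot\upsilon}$.
- **(S)** The quadratic form of $K^{1/2}$ vanishes on the span of the $A_l$ in $H_1(\Sigma,\mathbb Z)$. Thus, on an annulus $r_1<|w|<r_2$ whose core lies in this span, $dw$ has a single-valued square root in $K^{1/2}$.

Give $K^{1/2}|_{\Sigma^\circ}$ the flat connection for which $\sqrt\omega$ is horizontal. On an annulus as in (S), if $\omega/d\log w$ has winding number $k$, its monodromy is $(-1)^{k+1}$.

Let $e^{2\pi i\alpha_l}$ and $e^{2\pi i\beta_l}$ be the monodromies of $\mathcal N\otimes K^{-1/2}$ along $A_l$ and $B_l$. We choose $\alpha$ and $\beta$ holomorphically on a small open subset of $\mathcal M$. By the curvature formula, a variation $\dot P$ of $P$ changes them by
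$$\dot\alpha_l=\frac1{(2\pi i)^2}\oint_{A_l}\dot P\,\omega,\qquad\dot\beta_l=\frac1{(2\pi i)^2}\oint_{B_l}\dot P\,\omega.\tag{5.3}$$
Hence $\partial\alpha/\partial\kappa$ is invertible. So $\lambda=(\alpha,\rho)$, with one $\rho_{p_0}$ omitted, is a system of local coordinates. Moreover $\partial\beta/\partial\alpha=\tau$ is symmetric, and we may choose a function $\mathcal F(\alpha,\rho)$ with $\partial\mathcal F/\partial\alpha=\beta$.

Let $\mathcal F_\lambda^{(2)}$ be the Taylor polynomial of degree two of $\mathcal F$ at $\lambda$. We evaluate it at the points with $\alpha=n$ and $\rho=0$, and define
$$\Theta=\det\Big(\frac{\partial\alpha}{\partial\kappa}\Big)^{-1/2}\operatorname{Disc}^{-1/8}\sum_{n\in\mathbb Z^g}\exp\big(2\pi i\,\mathcal F_\lambda^{(2)}(n,0)\big).\tag{5.4}$$
With $\mathsf E=\sum_j\lambda_j\partial_{\lambda_j}$ and $\upsilon=(1-\mathsf E)\beta$, we have
$$\mathcal F_\lambda^{(2)}(n,0)=\tfrac12(\mathsf E-1)(\mathsf E-2)\mathcal F+n\cdot\upsilon+\tfrac12n\cdot\tau n.\tag{5.5}$$
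So $\Theta$ is a unit times $\theta(\upsilon,\tau)$.

**Theorem 5.2.** *Let $\hbar=2\pi$ and let $\xi$ be admissible. Near any $\kappa$ for which $\Sigma$ is smooth, and for any choices made above, $\Xi=c\,\Theta$ with $c\in\mathbb C^\times$ independent of $\kappa$.*

When the roots are simple, we use the logarithmic forms $\eta_j=(2\pi i)^{-2}(\partial_{\lambda_j}P)\,\omega$. Their $A$-periods, $B$-periods and periods around the punctures are $\partial_{\lambda_j}\alpha$, $\partial_{\lambda_j}\beta$ and $\partial_{\lambda_j}\rho$.

**Lemma 5.3.** *Where $\Sigma$ is smooth, $\Xi$ and $\Theta$ have the same divisor as functions of $\kappa$.*

*Proof.* Suppose first that the roots are simple. Then $\omega$ vanishes to order $d-1$ at $p$. By (5.2), the connection on $\mathcal N\otimes K^{-1/2}$ has residue $-\rho_p$ there.

Add $2\pi i\sum_j\lambda_j\eta_j$ to this connection. The result has no poles, trivial $A$-monodromy, and $B$-monodromy $e^{2\pi i\upsilon}$. Thus $\mathcal N\cong K^{1/2}\otimes L_\upsilon$. By continuity, this also holds when roots coincide. Now apply (R) and Theorem 4.3. ∎

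### 5.3. Changes of marking and degenerations

In this subsection $\xi$ is fixed and the roots are simple. The first lemma is a version of the modular invariance observed by Eynard–Mariño [EM].

**Lemma 5.4.** *Changing the choices multiplies $\Theta$ by a nonzero constant. If the $A_l$ are unchanged and $\alpha$ becomes $\alpha-k$, then the new term of index $n$ in (5.4) is this constant times the old term of index $n+k$.*

*Proof.* Changing the fractional powers, or adding a function of $\rho$ to $\mathcal F$, multiplies all terms by one constant. The remaining changes are generated by the following four.

(a) Add an integer to $\alpha_l$, or a loop around a puncture to $A_l$. This is an affine change of the coordinates $\lambda$ that permutes the points $(n,0)$. Taylor polynomials are compatible with affine changes.

(b) Add an integer to $\beta_l$, or a loop around a puncture to $B_l$. This adds $k\alpha_l$ or $\rho_p\alpha_l$ to $\mathcal F$. These polynomials have degree at most two and take integer values at $(n,0)$. So no term changes.

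(c) Replace $B$ by $B+MA$, with $M$ integral and symmetric. We have $\theta(\upsilon+\frac12\operatorname{diag}M,\tau+M)=\theta(\upsilon,\tau)$, so $K^{1/2}$ is twisted by $L_{\frac12\operatorname{diag}M}$. Hence $\beta$ becomes $\beta+M\alpha+\frac12\operatorname{diag}M$. This adds $\frac12(\alpha\cdot M\alpha+\alpha\cdot\operatorname{diag}M)$ to $\mathcal F$, which is again integral at $(n,0)$.

(d) Replace $(A,B)$ by $(B,-A)$. Then $K^{1/2}$ is unchanged, and $\mathcal F$ becomes its Legendre transform $\mathcal F-\alpha\cdot\beta$. The Legendre transform commutes with taking Taylor polynomials of degree two. By Poisson summation, the sum in (5.4) is multiplied by $\det(-i\tau)^{1/2}$. At the same time, $\det(\partial\alpha/\partial\kappa)$ is multiplied by $\det\tau$.

If the $A_l$ are unchanged, only (a), (b) and (c) are needed. This gives the second claim. ∎

By Lemmas 5.3 and 5.4, $d\log(\Xi/\Theta)$ is a single-valued holomorphic one-form on $\{\kappa:\operatorname{Disc}\ne0\}$.

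**Lemma 5.5.** *This one-form extends holomorphically to every point where the only singularity of $\Sigma$ is one ordinary node.*

*Proof.* The form $\omega$ has a nonzero residue at the node. So the vanishing cycle is nonzero in $H_1(\Sigma)$, and the nodal curve is irreducible. Take the vanishing cycle as $A_1$. Choose the marking so that $B_1$ crosses it once and the other loops avoid it.

The monodromy of $\nabla^{\rm hol}$ along $A_1$ is holomorphic in the parameters. It equals $1$ on the discriminant, where $A_1$ bounds a holomorphic disc. On the vanishing annulus, $\omega/d\log w$ has winding number zero, so $K^{1/2}$ has monodromy $-1$. We may therefore write
$$\alpha_1=\tfrac12+\varepsilon,$$
with $\varepsilon=0$ on the discriminant. By (5.3), $\partial\varepsilon/\partial\kappa_0\ne0$. So $\varepsilon$ is a unit times $\operatorname{Disc}$.

On the nodal curve, a section of the dualizing sheaf is still determined by its $A$-periods. Thus $\det(\partial\alpha/\partial\kappa)$ is a unit, and $\lambda$ remains a coordinate system.

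By the Picard–Lefschetz formula [Fa, Ch. III], $\oint_{B_1}\eta_j-\frac{\log\varepsilon}{2\pi i}\oint_{A_1}\eta_j$ is holomorphic. The other $B$-periods are holomorphic as well. Integrating twice, we may take
$$\mathcal F=\frac{\varepsilon^2\log\varepsilon}{4\pi i}+\text{holomorphic}.$$
The Taylor polynomial of degree two of $\varepsilon^2\log\varepsilon$, evaluated at $\varepsilon'$, is $\varepsilon'^2\log\varepsilon$ plus a polynomial in $\varepsilon,\varepsilon'$. Put $\varepsilon'=n_1-\frac12$. The sum in (5.4) becomes $\varepsilon^{1/8}Y(\kappa,0)$, where
$$Y(\kappa,b)=\sum_n\varepsilon^{n_1(n_1-1)/2}\,e^{2\pi i(\mathfrak q(n)+n\cdot b)},\qquad b\in\mathbb C^g.$$
Here $\mathfrak q$ is a quadratic polynomial with holomorphic coefficients. At $\varepsilon=0$, its Hessian in $n_2,\dots,n_g$ is the period matrix of the normalization. So $Y$ is holomorphic. The factor $\varepsilon^{1/8}$ cancels $\operatorname{Disc}^{-1/8}$, and $\Theta$ is a unit times $Y(\kappa,0)$.

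It remains to compare divisors. The bundles $L_b$ extend over the nodal fibres. By (R), the divisor of $Y$ and the theta divisor of $\mathcal N\otimes L_b$ agree on $\{\varepsilon\ne0\}$.

Neither divisor contains $\{\varepsilon=0\}$. Indeed, $Y$ restricts there to a nonzero Fourier series in $b$. Also, the $L_b$ exhaust $\operatorname{Pic}^0$ of the nodal curve, and a general line bundle of degree $g-1$ on an integral curve has no sections. So the two divisors coincide. Restricting to $b=0$ and using Theorem 4.3, we see that $\Xi/\Theta$ is a unit. ∎

**Lemma 5.6.** *Let $\kappa(s)$ be an affine line not contained in the discriminant. On the sector $|s|\gg0$, $|\arg s|<2\pi$, every determination of $\Theta$ satisfies $\log|\Theta|\le c\,(\log|s|)^4$.*

*Proof.* We first express all second derivatives of $\mathcal F$ by periods. We know that $\partial_{\lambda_j}\partial_{\alpha_l}\mathcal F=\oint_{B_l}\eta_j$.

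For $p\ne p_0$, choose a path $\Gamma_p$ from $p_0$ to $p$ that has zero intersection with the marking. Truncate it at both ends on curves $\{w=\delta\}$, where $w$ is the monomial coordinate at the puncture. Let $\Pi_{pj}$ be the limit of $\int_{\Gamma_p}\eta_j$ as $\delta\to0$, after subtracting the divergent multiple of $\log\delta$.

Before the limit, $\sum_j\big(\int_{\Gamma_p}\eta_j\big)d\lambda_j$ is a constant times the fibre integral of $dz_1\wedge dz_2$ over the truncated paths. It is closed, because $dz_1\wedge dz_2$ is closed and vanishes on the curves $\{w=\delta\}$. The subtracted terms have constant coefficients. Hence $\sum_j\Pi_{pj}\,d\lambda_j$ is closed.

Riemann's bilinear relation gives $\Pi_{p,\alpha_l}=\oint_{B_l}\eta_{\rho_p}=\partial_{\rho_p}\partial_{\alpha_l}\mathcal F$. Differentiating in $\rho_{p'}$ and using closedness, we find that
$$\partial_{\rho_p}\partial_{\rho_{p'}}\mathcal F-\Pi_{p,\rho_{p'}}\quad\text{is independent of }\kappa.\tag{5.6}$$

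After a base change $s=\sigma^{-k}$, the pointed curves over the line extend to a stable family at $\sigma=0$. By Lemma 5.4 we may choose the marking freely. For the $A_l$, take $A$-cycles of the normalized components of the central fibre, together with small circles around the nodes outside a spanning tree of the dual graph.

The $A$-periods and the residues at the punctures then determine a logarithmic differential on the central fibre too. Hence the $\eta_j$ extend holomorphically as sections of the relative dualizing sheaf twisted by the punctures. It follows that their $B$-periods are $O(\log|s|)$. It also follows that $\operatorname{Im}\tau$, the Gram matrix of the $\eta_{\alpha_l}$, is bounded below by a positive constant.

The functions $e^{z_1},e^{z_2}$ are meromorphic on the total space. Their divisors lie on the punctures and the central fibre. Each monomial coordinate $w$ is therefore a power of $\sigma$ times a local coordinate at its puncture, so $\Pi_{pj}=O(\log|s|)$. By (5.6), all second derivatives of $\mathcal F$ are $O(\log|s|)$ along the line.

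Along each $A_l$, the function $e^{z_j}$ is a power of $\sigma$ times a unit. Thus $\alpha_l$ is a constant multiple of $\log\sigma$ plus a holomorphic function. Integrating along the line, we see that the first derivatives of $\mathcal F$ are $O(\log^2|s|)$, and that $\mathcal F=O(\log^3|s|)$. In particular $\upsilon=O(\log^2|s|)$. By (5.5), the sum in (5.4) is at most $\exp O(\log^4|s|)$ in modulus.

Finally, $\operatorname{Disc}$ and $\det(\partial\alpha/\partial\kappa)$ are nonzero meromorphic functions of $\sigma$. ∎

### 5.4. Proof of Theorem 5.2

Suppose first that $\xi$ is general. Then the roots are simple, and outside a subset of codimension two in $\mathbb C^g$ every singular curve has just one node. By Lemma 5.5 and Hartogs' theorem, $d\log(\Xi/\Theta)$ extends to a closed holomorphic one-form on $\mathbb C^g$. So $\Theta$ continues to an entire function, and $\Xi=e^f\Theta$ with $f$ entire.

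Consider a line through a fixed point where $\Xi\cdot\operatorname{Disc}\ne0$. By (2.2) and Lemma 5.6, both $\Xi$ and $\Theta$ have Nevanlinna characteristic $o(|s|)$ on this line. The same then holds for the entire function $e^f$. Thus $\operatorname{Re}f\le o(|s|)$, and $f$ is constant on the line by the Borel–Carathéodory inequality. Hence $f$ is constant.

An arbitrary admissible $\xi$ is a limit of general ones. The function $\Theta$ is locally holomorphic on $\mathcal M$, and $\Xi$ is continuous in $\xi$. So the identity $\Xi(\kappa)\Theta(\kappa')=\Xi(\kappa')\Theta(\kappa)$ passes to the limit. Since $\Xi(0)=1$, Lemma 5.3 shows that neither function vanishes identically. ∎

## 6. The large radius formula

It remains to write Theorem 5.2 in the frame determined by $X$. Fix a regular unimodular triangulation of $\Delta$. Its *large radius domain* consists of the $a$ for which the piecewise linear extension of $m\mapsto\log|a_m|$ is concave and bends by at least a large constant along every interior edge.

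We use the standard description of the curves in this domain (see [Mi]). They are smooth, and the edge polynomials have simple roots. The curve $\Sigma^\circ$ consists of one pair of pants for each triangle and one annulus for each edge $[m,m']$. On that annulus, $P_m$ and $P_{m'}$ dominate the other monomials.

For each $m\in\Delta\cap\mathbb Z^2$, there is a torus $\{x=\text{const}\}$ on which $P_m$ dominates the sum of the other monomials. Let $\langle\cdot\rangle_m$ denote the average over it. The *flat coordinates* are
$$t_m=\log a_m+\big\langle\log(P/P_m)\big\rangle_m.$$
We have $t_{m_0}=0$. Because of the signs in $P$, this is the quantum mirror map at $\hbar=2\pi$, including the B-field [DKS, §§2.2–2.3].

Let $a$ be positive and $m\in I$. For a suitable $y\in\pi\mathbb Z^2$, the sign of $P_{m'}$ is $(-1)^{(m_1'-m_1+1)(m_2'-m_2+1)}$, up to a common factor. So every neighbour of $m$ has the sign opposite to that of $m$. By Viro's patchworking, $\Sigma^\circ$ contains a real oval $B_m$ that runs once through each annulus adjacent to $m$. Orient it counterclockwise in the $x$-plane.

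The *prepotential* is defined, up to a function of $\xi$, by
$$\frac{\partial F_0}{\partial t_m}=\oint_{B_m}x_1\,dx_2,\qquad m\in I,$$
and by analytic continuation. These periods are the areas of the amoeba holes studied in [KO]. Genus zero mirror symmetry [CKYZ, FLZ] identifies $F_0$ with the genus zero free energy of $X$, up to terms that only affect $A(\xi)$ in (1.2). In (1.3), the Jacobian is that of $(t_m)_{m\in I}$ at fixed $\xi$.

**Theorem 6.1.** *Let $\hbar=2\pi$ and let $\xi$ be positive. There is a constant $A(\xi)$ such that, in the large radius domain,*
$$\Xi(e^\mu)=\sum_{n\in\mathbb Z^g}\exp J(\mu+2\pi in),$$
*where*
$$J=A(\xi)+\frac1{8\pi^2}(\mathsf E-1)(\mathsf E-2)F_0-\frac12\log\det\Big(\frac{\partial t}{\partial\kappa}\Big)-\frac18\log\operatorname{Disc}.$$
*The series converges absolutely.*

*Proof.* We start at a positive point $a$. Let $\delta_{mm'}$ be the core of the annulus of $[m,m']$, oriented so that its class in $H_1(T)$ is $(m-m')^\perp$. Its intersection number is $1$ with $B_m$, $-1$ with $B_{m'}$, and $0$ with the other ovals. The three cores around a triangle sum to zero.

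For $m\in I$, let $A_m$ be the sum of the cores along an edge path from $m$ to $m_0$. Then $(A_m,B_m)$ is a marking. In $H_1(\Sigma)$, every core lies in the span of the $A_m$.

We claim that $\mathcal N\otimes K^{-1/2}$ has monodromy $e^{t_m-t_{m'}}$ along $\delta_{mm'}$. Change basis so that $m=(-k,j)$ and $m'=(-k,j+1)$. The annulus is a graph $e^{z_2}=v(w)$, and $\delta_{mm'}$ is a counterclockwise circle in $w$. By (4.3), $v(w)$ is close to the root
$$v_0=(-1)^{k+1}e^{2\pi i\nu}\,a_m/a_{m'}$$
of $P_m+P_{m'}$. Let $\ell$ be the average of $\log(v(w)/v_0)$ over the circle. Jensen's formula in the variable $e^{z_2}$ gives
$$t_m-t_{m'}=\log(a_m/a_{m'})+\ell.$$
By (5.1), the monodromy of $\nabla^{\rm hol}$ is $e^{-2\pi i\nu}v_0e^\ell$. The winding number of $\omega/d\log w$ is $k$, so $K^{1/2}$ contributes $(-1)^{k+1}$. This proves the claim.

We may therefore take $2\pi i\alpha_m=t_m$. At a puncture corresponding to a boundary edge $[m,m']$, taken clockwise, we get $2\pi i\rho_p=t_m-t_{m'}$. The branch is correct because the $t_m$ are real at positive points. So $\lambda$ and $t$ differ by a linear change of coordinates, and they have the same Euler operator.

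The oval $B_m$ lifts to a closed loop in $\mathbb C^2$ with constant $y$. Hence
$$\beta_m\in\frac1{4\pi^2}\oint_{B_m}x_1\,dx_2+\tfrac12\mathbb Z.$$
We may thus take $2\pi i\mathcal F=F_0/4\pi^2$ plus a linear function, and linear functions are killed by $\mathsf E-1$. By (5.5), for a suitable $A(\xi)$ the term of index $0$ in $\Xi=c\,\Theta$ is $e^{J(\mu)}$.

Now continue all the data along the segment from $\mu$ to $\mu-2\pi ik$, where $k\in\mathbb Z^g$. This segment stays in the large radius domain. The cores, and hence the $A_m$, return to themselves, while $\alpha$ becomes $\alpha-k$. By Lemma 5.4, the term of index $n$ continues to $c_k$ times the term of index $n+k$, with $c_k$ independent of $n$.

The sum of the terms is $\Xi$, which is single-valued and not identically zero. So $c_k=1$. The term of index $k$ is therefore $e^{J(\mu-2\pi ik)}$, and the theorem follows by analytic continuation in $\mu$. ∎

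**Remark 6.2.** Let $n_m$ be the number of triangles containing $m\in I$. The dominant monomial of $\operatorname{Disc}$ has degree $n_m$ in $\kappa_m$ [GKZ, Ch. 10]. Hence (1.3) equals $\sum_m(\frac12-\frac{n_m}8)\mu_m$ plus a $2\pi i$-periodic function. The linear part is the sum of the usual linear terms $\frac{6-n_m}{12}\mu_m$ of $F_1$ and $-\frac{n_m}{24}\mu_m$ of $F_1^{\rm NS}$. The periodic part comes out of the sum (1.1) as a nonvanishing factor. So the theta function $e^{-J(\mu)}\sum_ne^{J(\mu+2\pi in)}$ of [CGM], and its quantization condition, do not depend on how the genus one instanton terms are defined.

## References

[At] M. Atiyah, *Riemann surfaces and spin structures*, Ann. Sci. École Norm. Sup. 4 (1971).

[BGT] G. Bonelli, A. Grassi, A. Tanzini, *Seiberg–Witten theory as a Fermi gas*, Lett. Math. Phys. 107 (2017).

[CGM] S. Codesido, A. Grassi, M. Mariño, *Spectral theory and mirror curves of higher genus*, Ann. Henri Poincaré 18 (2017).

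[CKYZ] T.-M. Chiang, A. Klemm, S.-T. Yau, E. Zaslow, *Local mirror symmetry: calculations and interpretations*, Adv. Theor. Math. Phys. 3 (1999).

[CT] J.-M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).

[De] P. Deligne, *Le symbole modéré*, Publ. Math. IHÉS 73 (1991).

[DKS] C. Doran, M. Kerr, S. Sinha Babu, *$K_2$ and quantum curves*, arXiv:2110.08482.

[EM] B. Eynard, M. Mariño, *A holomorphic and background independent partition function for matrix models and topological strings*, J. Geom. Phys. 61 (2011).

[Fa] J. Fay, *Theta functions on Riemann surfaces*, Lecture Notes in Math. 352, Springer, 1973.

[FLZ] B. Fang, C.-C. M. Liu, Z. Zong, *On the remodeling conjecture for toric Calabi–Yau 3-orbifolds*, J. Amer. Math. Soc. 33 (2020).

[GHM] A. Grassi, Y. Hatsuda, M. Mariño, *Topological strings from quantum mechanics*, Ann. Henri Poincaré 17 (2016).

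[GKZ] I. Gelfand, M. Kapranov, A. Zelevinsky, *Discriminants, resultants, and multidimensional determinants*, Birkhäuser, 1994.

[GW] S. Gukov, E. Witten, *Branes and quantization*, Adv. Theor. Math. Phys. 13 (2009).

[HK] M.-x. Huang, A. Klemm, *Direct integration for general Ω backgrounds*, Adv. Theor. Math. Phys. 16 (2012).

[HKT] Y. Hatsuda, H. Katsura, Y. Tachikawa, *Hofstadter's butterfly in quantum geometry*, New J. Phys. 18 (2016).

[Jo] D. Johnson, *Spin structures and quadratic forms on surfaces*, J. London Math. Soc. 22 (1980).

[KM] R. Kashaev, M. Mariño, *Operators from mirror curves and the quantum dilogarithm*, Comm. Math. Phys. 346 (2016).

[KO] R. Kenyon, A. Okounkov, *Planar dimers and Harnack curves*, Duke Math. J. 131 (2006).

[LST] A. Laptev, L. Schimmer, L. Takhtajan, *Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves*, Geom. Funct. Anal. 26 (2016).

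[Mi] G. Mikhalkin, *Decomposition into pairs-of-pants for complex algebraic hypersurfaces*, Topology 43 (2004).

[MZ] M. Mariño, S. Zakany, *Wavefunctions, integrability, and open strings*, arXiv:1706.07402.

[Si] B. Simon, *Trace ideals and their applications*, 2nd ed., Amer. Math. Soc., 2005.

[SY] Y.-H. Suen, Y. Yau, *Brane quantization of $A_n$-resolutions*, arXiv preprint, June 2026.

[Za] S. Zakany, *Quantized mirror curves and resummed WKB*, arXiv:1711.01099.
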